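\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathcal X}
\newcommand{\Res}{\mathcal R}
\newcommand{\U}{\mathcal U}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathbb E}
\newcommand{\lam}[1]{\langle #1\rangle}
\newcommand{\sect}[1]{\bigskip{\bf #1. }}
\newcommand{\stat}[2]{\medskip{\bf #1. }{\sl #2}\medskip}

\begin{document}

\begin{center}
{\bf\LARGE On the instability and controllability of parallel flows of an ideal fluid in the norm of Arnold's theorem}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\sect{1}This work concerns an ideal incompressible fluid in the channel $M=\T\times[0,H]$, where $\T=\mathbb R/2\pi\mathbb Z$. Its velocity $u(t,x,y)$ is tangent to the walls and satisfies the Euler equations
\begin{equation}\label{euler}
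u_t+(u\cdot\nabla)u+\nabla P=f,\qquad \nabla\cdot u=0 .
\end{equation}
The external force $f$ is also divergence free and tangent to the walls. We write $\omega=\pa_yu_1-\pa_xu_2$ for the vorticity. A parallel flow $(U(y),0)$ is steady when $f=0$, and we identify it with its profile $U$. The problem is to find which flows can be reached from it, in a long time, by a small disturbance.

For $f=0$ the following quantities are conserved: the circulations along the walls, the momentum, the energy, and the distribution function of the vorticity. From these, Arnold [A1], [A2] derived the stability in the $H^1$ norm of the velocity of certain steady flows whose vorticity is a monotone function of the stream function; see [Bu], [W] for later extensions.

Shnirelman [S1] asked what happens in the $L^2$ norm, which does not control the vorticity. He stated, with an outline of a proof, that any two parallel flows with equal momenta and energies are joined by a force arbitrarily small in $L^1(0,T;L^2)$. He also observed that Arnold's flows resist all forces which are small in $L^1(0,T;H^1)$. In [S2] he announced that on the torus controllability holds in the space $C$ and fails in $C^1$.

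This leaves the question whether Arnold's mechanism is the only source of stability in Arnold's own norm. An unstable eigenvalue gives nonlinear instability [L]. But many flows outside Arnold's classes have no such eigenvalue, and near some monotone ones all Gevrey-small perturbations supported away from the walls are damped [B-M], [I-J], [M-Z]. The small vortices found in [L-Z] prevent damping at low regularity, but they stay near the basic flow. The control theorems of [C] and [A-S] use controls which are not small.

We answer the question, in the forced setting of [S1], for monotone parallel flows. The classical integrals turn out to be the only obstruction.

\sect{2}We call a smooth profile {\it monotone} if $U'$ has no zeros on $[0,H]$. Throughout, $1<p<\infty$; Arnold's norm corresponds to $p=2$.

\stat{Definition 1}{Let $Z$ be a normed space of vector fields. A flow $U$ is transferred into a flow $V$ at $Z$-cost less than $\eps$ if (\ref{euler}) has a smooth solution on some interval $[0,T]$ which starts at $U$, ends at $V$, and has $\int_0^T\|f\|_Z\,dt<\eps$.}

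The first result is a converse to Arnold's theorems.

\stat{Theorem 1}{Let $U$ be a smooth profile, and $J$ a closed interval on which $U'\ne0$. Suppose that there is no $c\in\mathbb R$ for which the vorticity $U'$ is, on $J$, a monotone function of the stream function $\int(U-c)\,dy$. Then there is $C>0$ such that, for every $\eps>0$, the flow $U$ is transferred at $W^{1,p}$-cost less than $\eps$ into a parallel flow $V$ with $\|U-V\|_{L^2}>C$.}

There is no spectral hypothesis. A monotone profile is unstable in this sense whenever $U''$ changes sign twice, however close it is to the Couette flow. One inflection point may also suffice. Take $U=\xi+a\xi^3+b\xi^4$, with $\xi=y-H/2$, $a>0$, and small $b\ne0$. This profile has no unstable eigenvalues, by Fj{\o}rtoft's criterion, and Theorem 1 applies to it.

Theorem 1 comes from a complete description of the monotone flows which can be joined to each other.

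\stat{Theorem 2}{Let $U$ and $V$ be monotone profiles. Then $U$ is transferred into $V$ at arbitrarily small $W^{1,p}$-cost if and only if $U'$ and $V'$ have the same distribution function and
\begin{equation}\label{int}
U(0)=V(0),\quad U(H)=V(H),\quad \int U=\int V,\quad \int U^2=\int V^2 .
\end{equation}}

In H\"older norms the distribution of vorticity ceases to matter.

\stat{Theorem 3}{Let $U$ and $V$ be monotone profiles, and $0<\alpha<1$. Then $U$ is transferred into $V$ at arbitrarily small $C^\alpha$-cost if and only if (\ref{int}) holds.}

Necessity is immediate in both theorems. A force of cost $\eps$ changes the quantities in (\ref{int}) by $O(\eps)$. For the $W^{1,p}$-cost it also changes the monotone rearrangement of the vorticity by $O(\eps)$ in $L^p$. In Section 8 we show that Theorem 2 fails for $p=\infty$, and that it fails without monotonicity.

The construction stores vorticity in very thin horizontal layers. A very small force tilts the layers, and the shear then turns them into a wave. This is the Orr mechanism [O], triggered as in a fluid echo [V-M-W]. The wave changes the mean flow slightly and is sheared back into thin layers. The main point is that these layers can be re-sorted at no cost, so that the same vorticity may be used any number of times.

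\sect{3}In this section we reduce Theorems 1--3 to one statement about layered flows. By a Galilean transformation and a reflection, we may assume that monotone profiles increase and vanish at $y=0$. All circles carry normalized measure, and a bar denotes the mean over the circle.

A {\it state} is a smooth divergence-free field which is parallel near the walls and vanishes on the lower wall. It has the form $(U(y)+\psi_y,-\psi_x)$, with $\psi$ supported away from the walls. A {\it path} is a smooth family of states, parallel in a fixed neighborhood of the walls. Its {\it residual} is $\Res=\omega_t+u\cdot\nabla\omega$, and its {\it cost} is $\int\|\Res\|_p\,dt$.

Every path solves (\ref{euler}) with a force which has vorticity $\Res$ and zero circulation along the lower wall. Hence $\|f\|_{W^{1,p}}\le C\|\Res\|_p$.

Let $d(u,\tilde u)$ be the infimum of the costs of paths from $u$ to $\tilde u$. It satisfies the triangle inequality, since a corner can be smoothed by changing time on a short interval. Fast linear interpolation gives
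\begin{equation}\label{jump}
d(u,\tilde u)\le\|\omega-\tilde\omega\|_p .
\end{equation}
The symmetry $(t,x)\mapsto(-t,-x)$ shows that $d$ is symmetric on parallel states. Let $\X$ be the completion of the set of parallel states in this pseudometric, with points at distance zero identified. By (\ref{jump}), every vorticity in $L^p(0,H)$ defines a point of $\X$. We denote this point either by the vorticity or by the profile.

\stat{Definition 2}{A pattern is a measurable function $G(\theta,y)$ on $\T\times[0,H]$ which lies between two positive constants. It is called smooth if it is of class $C^\infty$ and does not depend on $\theta$ near $y=0$ and $y=H$.}

We prove in Theorem 6 that, for a smooth pattern, the vorticities $G(\lambda y,y)$ converge in $\X$ as $\lambda\to+\infty$. Denote the limit by $[G]$. By (\ref{jump}),
\begin{equation}\label{lip}
d([G],[\tilde G])\le\|G-\tilde G\|_p .
\end{equation}
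So $[G]$ is defined for all patterns by continuity.

Divide $[0,H]$ into {\it zones} by points $0=y_0<\dots<y_m=H$. Choose {\it levels} $0<\sigma_0(y)<\sigma_1(y)$ which are constant in each zone. A Lipschitz profile with $U(0)=0$ is {\it admissible} if $\sigma_0\le U'\le\sigma_1$. For such a profile let $S(\cdot,y)$ equal $\sigma_1$ on an arc starting at $\theta=0$ and $\sigma_0$ elsewhere, with $\bar S=U'$. Put
$$\lam U=[S].$$
By (\ref{lip}), this point depends continuously on $(U',\sigma_0,\sigma_1)$ under bounded convergence in measure. For fixed levels,
\begin{equation}\label{hold}
d(\lam U,\lam V)\le C\|U'-V'\|_1^{1/p}.
\end{equation}

\stat{Theorem 4}{If two admissible profiles $U$ and $V$ agree at all the points $y_i$ and satisfy (\ref{int}), then $\lam U=\lam V$.}

It is convenient to use the velocity $v=U(y)$ as a coordinate. The {\it density} of a profile is $\rho(v)=dy/dv=1/U'$. Since
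$$\int U^j\,dy=\int v^j\rho\,dv,$$
the height, the momentum and the energy are linear in $\rho$. We call these three integrals, $j=0,1,2$, the {\it moments}. Equimeasurable vorticities have equimeasurable densities. For densities lying between fixed positive constants, $U'$ depends continuously on $\rho$ in $L^p$.

\medskip
{\it Proof of Theorem 2.} We show that $d(U,V)=0$, assuming only that $U'$ and $V'$ are measurable and lie between positive constants. Rescale time so that $U(H)=1$, and let $\rho,\tilde\rho$ be the densities. As in [S1], we use transpositions of adjacent layers.

Divide $[0,1]$ into $n$ equal cells, and let $\rho_n$ be the cell average of $\rho$. Let $\tilde\rho_n$ be the permutation of $\rho_n$ which is ordered like the cell average of $\tilde\rho$. Monotone rearrangement is an $L^1$-contraction, so $\tilde\rho_n\to\tilde\rho$ in $L^1$.

Split each cell into $n$ equal subcells. We pass from $\rho_n$ to $\tilde\rho_n$ in $n$ rounds. In the $k$-th round we apply the permutation to the $k$-th subcells of all the cells. After this round the moments differ by $O(1/n)$ from those of $(1-k/n)\rho_n+(k/n)\tilde\rho_n$.

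A round consists of at most $2n$ moves, each of which slides one subcell past others by adjacent transpositions. During a move the moments vary by $O(n^{-2})$. We thus obtain a chain of adjacent transpositions along which the moments stay within $o(1)$ of those of $\rho$.

Fix $\delta>0$. Transplant all these densities affinely to $[\delta,1]$, and extend them by the constant $H$ to $[0,\delta]$. Add to each a quadratic polynomial on $[0,\delta]$, so that its moments become exactly those of the transplanted $\rho$. For large $n$ the values on $[0,\delta]$ lie between $H/2$ and $2H$.

Now apply Theorem 4 to two consecutive distinct members of the chain, with the following zones. The first is $0\le v\le\delta$, with levels $1/(2H)$ and $2/H$. The two transposed subcells form a zone whose levels are their two vorticities. Every other subcell is a zone whose lower level is its vorticity.

The pattern $S$ of a member of the chain is the same whichever neighbor we compare it with. Hence all members define one point of $\X$. By (\ref{lip}), this point is within $C\delta^{1/p}$ of the first and the last member. Letting $n\to\infty$ and then $\delta\to0$, we get $d(U,V)=0$. $\square$

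\medskip
{\it Proof of Theorem 3.} Take one zone, with levels below and above all values of $U'$ and $V'$. Then $\lam U=\lam V$. The point $\lam U$ is a limit in $\X$ of smooth profiles which have uniformly bounded derivatives and tend uniformly to $U$. They therefore tend to $U$ in $C^\alpha$. The same holds for $V$. It remains to choose $p$ with $W^{1,p}\subset C^\alpha$, and to use fast linear interpolation at the two ends. $\square$

\medskip
{\it Proof of Theorem 1.} First let $J=[0,H]$. Exchange the parts of $\rho$ on $[v,v+\tau]$ and $[w,w+\tau]$ by translation. The first and second moments change by a smooth function of $\tau$, whose derivative at $0$ is
$$e(v,w)=(\rho(v)-\rho(w))\,(w-v,\ w^2-v^2).$$

Suppose that all these vectors lie in a closed half-plane bounded by a line through $0$. Then the continuous function $\rho$ is a monotone function of a nonconstant polynomial of degree at most two. If the polynomial is monotone on the range of $U$, then $U'$ is monotone in $y$, and any $c$ outside this range contradicts the hypothesis. Otherwise $\rho=F((v-c)^2)$ with $F$ monotone. Then the stream function $\int(v-c)\rho\,dv$ is a strictly increasing function of $(v-c)^2$, and this is again a contradiction.

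So finitely many of the vectors $e(v,w)$ span the plane and satisfy a linear relation with positive coefficients. We may take all their points $v,w$ distinct and interior. The implicit function theorem gives small positive lengths for which the exchanges together preserve the moments. We obtain a Lipschitz profile $V\ne U$ with $d(U,V)=0$. Smooth approximations of $V$ prove the theorem.

For general $J$, construct such a path in $\T\times J$, and let $\U(t,y)$ be its mean flow. In $M$, keep the same oscillating part and use the mean vorticity $\chi\U_y+(1-\chi)U'$. Here $\chi$ is supported in $J$ and equals $1$ outside thin layers at the ends of $J$. On the support of the oscillating part the velocity changes by a function of $t$, which tends uniformly to zero with the thickness of the layers. Elsewhere the residual is multiplied by $\chi$. So the cost increases arbitrarily little. $\square$

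\sect{4}We turn to the operations on thin layers. The first one changes their phase. For a function $g$ on $\T$, let $\pa^{-1}g$ be the primitive of $g-\bar g$ with zero mean.

\stat{Theorem 5}{Let $G$ be a smooth pattern, $\phi(y)$ a smooth function with $\phi'>0$, and $\beta_0,\beta_1:M\to\T$ smooth maps. If $u_i^\lambda$ are states with vorticities $G(\lambda\phi+\beta_i,y)+o(1)$ in $L^p$, then $d(u_0^\lambda,u_1^\lambda)\to0$ as $\lambda\to+\infty$.}

{\it Proof.} Lift $\beta_1-\beta_0$ to a measurable function $b_0$ with values in $[0,2\pi)$, and subtract $2\pi$ on the arc $0<x<\bar b_0(y)$. The new lift has zero mean in $x$. Cutting it off and mollifying, we get a smooth $b$, vanishing near the walls, with $\bar b=0$ and with $e^{ib}$ as close to $e^{i(\beta_1-\beta_0)}$ in $L^p$ as we wish.

Put $\tau=\lambda^{-1/2}$ and $\theta=\lambda\phi+\beta_0+tb/\tau$. For $0\le t\le\tau$ take the path with
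$$U'=\bar G,\qquad \psi=(\lambda\phi')^{-2}(\pa^{-2}G)(\theta,y)+\tau\,\pa_x^{-1}b/\phi'.$$
Its vorticity is
$$G(\theta,y)+\lambda^{-1}A(\theta,x,y,t/\tau)+\tau B(x,y),$$
where $A$ and $B$ have bounded derivatives. Its velocity is bounded, and $u_2=-\tau b/\phi'+O(\lambda^{-2})$. The two large terms $b/\tau$ and $\lambda\phi'u_2$ in $\theta_t+u\cdot\nabla\theta$ therefore cancel. So the residual is bounded, and the cost is $O(\tau)$. At the ends we use (\ref{jump}). $\square$

\medskip

To pass between the coordinates $y$ and $v$ we need a duality. For a function $g$ on $\T$ lying between positive constants, define
$$\Theta_g(\theta)=\theta+\pa^{-1}g(\theta)/\bar g,\qquad g^*\circ\Theta_g=1/g .$$
Then $\Theta_g$ is a bi-Lipschitz homeomorphism of $\T$, $\overline{g^*}=1/\bar g$, and $\Theta_{g^*}=\Theta_g^{-1}$. So $*$ is an involution. It commutes with rotations.

Let $R(\theta,v)>0$ be smooth and independent of $\theta$ near $v=0$. Let $U$ be the inverse of $\int_0^v\bar R$. Put
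$$\theta=\lambda\phi(v)+\beta(x,v),\qquad y=\int_0^vR(\theta,v)\,dv,$$
where $\phi$ and $\beta$ are smooth and $\phi'>0$. Integration by parts gives
$$U(y)=v+\frac{\pa^{-1}R(\theta,v)}{\lambda\phi'\bar R}+O(\lambda^{-2}).$$
Consequently the phase $\vartheta=\lambda\phi(U(y))+\beta(x,U(y))$ satisfies
\begin{equation}\label{conv}
\vartheta=\Theta_{R(\cdot,v)}(\theta)+O(\lambda^{-1}),\qquad
\frac1{R(\theta,v)}=R^*(\vartheta,U(y))+O(\lambda^{-1}).
\end{equation}

The second operation splits a pattern into a mixture of its M\"obius images. For $0\le r\le1/2$ define $\gamma_r:\T\to\T$ by
$$e^{i\gamma_r(z)}=\frac{e^{iz}+r}{1+re^{iz}} .$$
The mean in $z$ of $g^*(\theta+\gamma_r(z))$ is the Poisson integral $P_rg^*(\theta)$. Put
$$g_{r,\vartheta}=\big(g^*(\theta+\gamma_r(\cdot))\big)^*,\qquad\text{where }\ \vartheta=\Theta_{P_rg^*}(\theta).$$
For $g$ between fixed positive constants, this function depends continuously in $L^p$ on $(g,r,\vartheta)$. Replacing $g$ by $g(\cdot+\alpha)$ amounts to replacing $\vartheta$ by $\vartheta+\alpha$.

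\stat{Theorem 6}{(a) If $G$ is a smooth pattern and $\phi$ is smooth with $\phi'>0$, then $G(\lambda\phi(y),y)$ converges in $\X$ to a limit $[G]$ which does not depend on $\phi$.

(b) For every pattern, $[G]$ is unchanged by a measurable rotation $\theta\mapsto\theta+\alpha(y)$.

(c) For every pattern and every measurable $r(y)\in[0,1/2]$,
$$\big[\,G(\cdot,y)_{r(y),\lambda y}\,\big]\to[G]\qquad(\lambda\to+\infty).$$}

{\it Proof.} We use a known fact from the theory of long waves: in the variables $(x,v)$ the motion obeys a Vlasov equation (compare [Z]).

Let $G$ be smooth, $U'=\bar G$, and $R(\cdot,U(y))=G(\cdot,y)^*$. Extend $R$ past $U(H)$ as a smooth positive function of $v$ alone. For smooth $r(v)$ and $\phi(v)$, with $\phi'>0$, put
$$R_\lambda(z,v)=R(\lambda\phi(v)+\gamma_{r(v)}(z),v),\qquad \rho(t,x,v)=R_\lambda(tv-x,v),\quad t\ge0 .$$
Write $D=\pa_t+v\pa_x$ and $I=\int_0^v$. Then $D\rho=0$, and hence $DI^n\rho=nI^{n+1}\rho_x$.

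At the point $(x,y)=(x,I\rho)$ prescribe the velocity $u=(v,I^2\rho_x)$. Each particle keeps its value of $v$, and the Jacobian $\pa y/\pa v=\rho$ is constant along it. So $u$ is divergence free. Since $\pa_x|_y=\pa_x-(I\rho_x/\rho)\pa_v$, we find
$$\omega=\frac1\rho-I^2\rho_{xx}+\frac{(I\rho_x)^2}\rho,\qquad
\Res=D\omega=-2I^3\rho_{xxx}+\frac{2\,I\rho_x\,I^2\rho_{xx}}\rho .$$

The function $e^{i\gamma_r}$ is holomorphic in the disk. Therefore $\rho_x$ is a sum of terms
$$c_{lj}(v)\,e^{i(l\lambda\phi(v)+j(tv-x))}\qquad\text{with } lj>0 .$$
The coefficients do not depend on $\lambda$ or $t$. They are smooth, rapidly decreasing in $(l,j)$, and supported in a compact subinterval of $(0,U(H))$. Because $l$ and $j$ have the same sign, the $v$-derivative of each phase has modulus at least $c(\lambda+t)$.

Integration by parts now gives $I^n\pa_x^k\rho=O((\lambda+t)^{-n})$ for $k\ge1$. Thus
$$\omega=1/\rho+O((\lambda+t)^{-2}),\qquad \Res=O((\lambda+t)^{-3}).$$

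Let $U_\lambda$ be the inverse of $I\bar\rho$. Near $y=0$ our field is the parallel flow $U_\lambda$. Near $y=H$ it differs from $U_\lambda$ by $O((\lambda+t)^{-N})$, for every $N$ and with all derivatives. We cut off the stream function of this difference near $y=H$. The result is a path on $0\le t<\infty$ of cost $O(\lambda^{-2})$.

Let $G_\lambda(\cdot,y)=R_\lambda(\cdot,U_\lambda(y))^*$. Apply (\ref{conv}) and Theorem 5 at $t=0$, with the large parameter $\lambda$. Apply them again for fixed $\lambda$, with the large parameter $t$. We obtain
\begin{equation}\label{flight}
\lim_{\lambda\to\infty}\ \limsup_{t\to\infty}\ d\big(G(\lambda\phi(U),y),\ G_\lambda(tU_\lambda,y)\big)=0 .
\end{equation}

If $r=0$, then $U_\lambda=U$ and $G_\lambda(\vartheta,y)=G(\vartheta+\lambda\phi(U),y)$. By Theorem 5, the second argument in (\ref{flight}) may then be replaced by $G(tU,y)$. The choice $\phi(v)=v$ shows that this family is Cauchy, and general $\phi$ gives (a). Part (b) follows from Theorem 5 for smooth $G$ and $\alpha$, and then from (\ref{lip}).

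For (c) take $\phi=U^{-1}$. By (a) and (\ref{flight}), $[G_\lambda]\to[G]$. We have $\bar\rho=P_rR(\lambda\phi(v),v)$. Applying (\ref{conv}) to $P_rR$, we get
$$G_\lambda(\cdot,y)=G(\cdot,y)_{r(U(y)),\lambda y}+O(\lambda^{-1}).$$
This proves (c) for smooth data. In general, approximate $G(\cdot,y)$ and $r(y)$ for almost every $y$ by smooth data with the same bounds. The continuity of $g_{r,\vartheta}$ is uniform in $\vartheta$. So (\ref{lip}) and dominated convergence control the error uniformly in $\lambda$. $\square$

\sect{5}We can now sort the layers. A pattern is {\it two-level} if it takes only the values $\sigma_0(y)$ and $\sigma_1(y)$.

\stat{Theorem 7}{If $G$ is a two-level pattern and $\bar G=U'$, then $[G]=\lam U$.}

{\it Proof.} Call a two-level function on $\T$ {\it standard} if it equals $\sigma_1$ on a single arc. This property is preserved by $s\mapsto s_{r,\vartheta}$. We split $G$ and a standard pattern many times, keeping their means close, until both consist of almost pure layers. The splitting process is a variant of an analytic martingale [E].

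The mean of $g_{r,\vartheta}$ is $(P_rg^*)^*(\vartheta)$. Its average over $\vartheta$ is exactly $\bar g$, and
\begin{equation}\label{first}
\overline{g_{r,\vartheta}}=\bar g+r\,{\rm Re}\,(\kappa(g)e^{i\vartheta})+O(r^2),\qquad
\kappa(g)=-2\bar g^{\,2}\,\widehat{g^*}(1).
\end{equation}
Fix $\delta>0$. If $s$ is standard and $\bar s$ is at distance at least $\delta$ from both levels, then $|\kappa(s)|\ge c_\delta>0$.

For small $r$ and each $y$, define a Markov chain of pairs $(g_n,s_n)$, with $g_n$ two-level and $s_n$ standard. If $\bar s_n$ is within $\delta$ of a level, we say that the chain has stopped, and put $r_1=r_2=0$. Otherwise put
$$r_1=r,\qquad r_2=r\,|\kappa(g_n)/\kappa(s_n)|\le C_\delta r,$$
and rotate $s_n$ so that $r_2\kappa(s_n)=r_1\kappa(g_n)$. In both cases choose $\vartheta$ uniformly at random and set
$$g_{n+1}=(g_n)_{r_1,\vartheta},\qquad s_{n+1}=(s_n)_{r_2,\vartheta}.$$

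We claim that for every two-level pattern $G$ and every standard pattern $S$, whatever their means,
\begin{equation}\label{chain}
d([G],[S])^p\le\int_0^H\E\|g_n-s_n\|_p^p\,dy ,
\end{equation}
where the chain starts at $(G(\cdot,y),S(\cdot,y))$. For $n=0$ this is (\ref{lip}). Assume it for $n$, and perform one step at each $y$ with $\vartheta=\lambda y+\alpha$. For every $\alpha\in\T$ the two resulting points of $\X$ tend to $[G]$ and $[S]$ as $\lambda\to\infty$, by Theorem 6. Apply (\ref{chain}) to them and average over $\alpha$. Fatou's lemma and Fubini's theorem give (\ref{chain}) for $n+1$.

Now let $\bar G=\bar S$. Then $\bar g_n-\bar s_n$ is a martingale starting at $0$. By (\ref{first}) its increments are $O_\delta(r^2)$, so
\begin{equation}\label{means}
\E|\bar g_n-\bar s_n|\le C_\delta\sqrt n\,r^2 .
\end{equation}

Next we show that the layers become pure. Consider the chain $g_n$ without stopping. We have $g_n^*=F\circ\mu_n$, where $F=g_0^*$, $\mu_0(w)=w$, and
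$$\mu_{n+1}(w)=\mu_n\Big(e^{i\theta_n}\frac{w+r}{1+rw}\Big).$$
The conditional density of $\theta_n$ is $\overline{g_{n+1}^*}/\overline{g_n^*}$. The product of these densities telescopes and is bounded. So for upper bounds we may take the $\theta_n$ independent and uniform.

Put $\zeta_n=\mu_n(0)$. Parseval's identity gives
$$\E\big(|\zeta_{n+1}|^2\,\big|\,\mu_n\big)\ge|\zeta_n|^2+r^2|\mu_n'(0)|^2=|\zeta_n|^2+r^2(1-|\zeta_n|^2)^2 .$$
Hence $a_n=\E(1-|\zeta_n|^2)$ satisfies $a_{n+1}\le a_n-r^2a_n^2$, and so $a_n\le1/(nr^2)$.

The variance of $\mu_n$ on the circle is $1-|\zeta_n|^2$. Also, $\mu_n$ preserves the measure of the circle on average. Thus, for every Lipschitz function $F_1$,
$$\E\,{\rm Var}(F\circ\mu_n)\le2\|F-F_1\|_2^2+C\,{\rm Lip}(F_1)^2a_n .$$
The left side therefore tends to zero as $nr^2\to\infty$. For a two-level function $g$, the distance from $\bar g$ to the nearer level is at most $C\,{\rm Var}(g^*)$.

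Finally, if $g$ and $s$ are two-level and one of their means is within $\delta'$ of a level, then
$$\|g-s\|_1\le|\bar g-\bar s|+2\delta'.$$
We apply this with the mean of $s_n$ if the chain has stopped, and with the mean of $g_n$ otherwise. Take $n=\lfloor r^{-3}\rfloor$ and let $r\to0$. With (\ref{means}) we get $\limsup\E\|g_n-s_n\|_1\le2\delta$ for almost every $y$. All these functions are bounded, so (\ref{chain}) gives $d([G],[S])^p\le C\delta$. $\square$

\medskip

Let $G$ be any pattern with admissible mean $\bar G=U'$. We may round it to the nearer level and then restore its mean by switching levels on a small set. This gives
\begin{equation}\label{round}
d([G],\lam U)\le C\,\big\|{\rm dist}(G,\{\sigma_0,\sigma_1\})\big\|_1^{1/p},
\end{equation}
where $C$ depends only on the levels and on $\sup G$.

\sect{6}The operations above preserve the mean flow. To change it we use short waves.

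Let $U$ be a monotone profile, $K$ a large integer, and $h=1/K$. We look for a flow $(\U(t,y)+\psi_y,-\psi_x)$ with $\U(-\infty,\cdot)=U$ and
$$\psi=h^2\Psi(t,\theta,y),\quad \bar\Psi=0,\quad \theta=K(x-\Phi),\quad \Phi=tU+\int_{-\infty}^t(\U-U)\,dt .$$
Put $g=\Delta\psi$. In the variables $(t,\theta,y)$ the unforced equations are
\begin{equation}\label{wkb}
\begin{aligned}
&g=\big(\pa_\theta^2+(h\pa_y-\Phi_y\pa_\theta)^2\big)\Psi,\\
&g_t=-h\big(\Psi_yg_\theta-\Psi_\theta g_y-\Psi_\theta\U_{yy}\big)_{\ne},\\
&\U_t=-\pa_y\overline{u_1u_2}=h^2\pa_y\overline{\Psi_\theta(h\Psi_y-\Phi_y\Psi_\theta)} .
\end{aligned}
\end{equation}
Here $\ne$ means that the $\theta$-mean is removed. We prescribe the incoming wave $g(-\infty)=g_-(\theta,y)$. It is smooth, has zero mean, and is supported in a compact interval $J\subset(0,H)$. It may also be a power series in $h$ with such coefficients.

Let $t_*=(1+t^2)^{1/2}$. Call a smooth function $A$ {\it tame} if $A$ and $t_*^2A_t$ are bounded together with all their derivatives in the other variables. Tame functions form an algebra, and they have smooth limits as $t\to\pm\infty$.

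The system (\ref{wkb}) has a solution in formal powers of $h$, with the following properties. The coefficients of $g$, $t_*^2\Psi$ and $\Phi/t_*$ are tame. Those of $\U_t$ are $O(t_*^{-3})$, with all $y$-derivatives. The coefficients of $\Psi$ and $\U-U$ are supported in $J$.

Indeed, at order $n$ the last two equations give $\U_n$ and $g_n$ as convergent time integrals of earlier terms. Since $\Phi_n=t\,\U_n(\pm\infty)+O(1)$, the function $\Phi_n/t_*$ is tame. The first equation then expresses $(1+t^2U'^2)\pa_\theta^2\Psi_n$ as a known tame function with zero mean. In particular,
$$\Psi=\frac{\pa^{-2}g_-}{1+t^2U'^2}+O(ht_*^{-2}),\qquad \U=U+O(h^2).$$

Truncate the series for $\Psi$ and $\U$ at a high order $N$. We get a path on the whole time axis with residual $O(h^Nt_*^{-2})$, which we call a {\it packet}. Its final profile is $U_+=\U(+\infty,\cdot)$. All these estimates hold in $C^\infty$. They are uniform when $U$ and $g_-$ range over bounded subsets of $C^\infty$ and $U'$ is bounded below.

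In the variables $(\theta,y)$ the particles move with velocity $h(\Psi_y,-\Psi_\theta)=O(ht_*^{-2})$. Let $(\xi,\ell)(t,\theta,y)$ be the coordinates which the particle had at $t=-\infty$. This map preserves area, and it differs from the identity by a tame function of size $O(h)$. Denote its limit at $+\infty$ by $(\xi_+,\ell_+)$.

Call a profile {\it regular} if it is smooth and $\sigma_0<U'<\sigma_1$ on each closed zone.

\stat{Theorem 8}{(a) A packet changes the moments by $O(h^N)$. With $w=\pa^{-1}g_-$, its final density is
\begin{equation}\label{flux}
\rho_+=\rho+\frac{\pi h^3}4\,\pa_v^3\big(\rho\,\overline{w^3}\big)+O(h^4)\quad\text{in }C^\infty .
\end{equation}
(b) Suppose that $U$ is regular, that $U'+g_-$ lies between the levels, and that $\ell_+(\theta,y_i)=y_i+O(h^N)$ for all $i$. Then
$$d(\lam U,\lam{U_+})=O(h^{N/p}).$$}

{\it Proof.} (a) Return to the variables $(t,x,y)$, and let $D=\pa_t+\U\pa_x$. Multiply the vorticity equation by $-\psi$ and average in $x$. This gives
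$$\tfrac12\pa_t\overline{|\nabla\psi|^2}+\U_y\,\overline{u_1u_2}
=\pa_y\big(\overline{\psi D\psi_y}-\overline{\psi\psi_xg}\big)+O(h^Nt_*^{-2}).$$
We have $\nabla\psi\to0$ as $t\to\pm\infty$. Together with the last equation in (\ref{wkb}), this proves the statement about the moments.

The $h^3$ term of $\overline{\psi D\psi_y}$ is a multiple of $\overline{w\,\pa^{-1}w}=0$. The $h^3$ term of $-\overline{\psi\psi_xg}$ is $\frac12\overline{w^3}(1+t^2U'^2)^{-2}$. Integrating in time, we find
$$U'\int\overline{u_1u_2}\,dt=h^3\pa_y\Big(\frac{\pi\,\overline{w^3}}{4U'}\Big)+O(h^4).$$
Now $U_+-U=-\pa_y\int\overline{u_1u_2}\,dt+O(h^N)$. To first order, the inverse function $y(v)$ changes by $-\rho\,(U_+-U)$. Since $\pa_v=\rho\,\pa_y$, we obtain (\ref{flux}).

(b) We add much finer layers to the packet, so that its vorticity is almost two-level. Take the standard function of a new variable $z\in\T$ with mean $U'+g_-$. Subtract this mean, mollify, and cut off near the walls. We get a smooth $Q(z,\theta,y)$ with zero mean in $z$. The sum $U'+g_-+Q$ lies between fixed positive constants, and is within $h^N$ of a two-level function in $L^1$.

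Keep $h$ and $Q$ fixed, and let $\mu$ be a large integer. Add to $\psi$ the function
$$\psi^\mu=\mu^{-2}|\nabla\xi|^{-2}(\pa_z^{-2}Q)(\mu\xi,\xi,\ell),$$
where $\nabla$ is the gradient in $(x,y)$. The function $t_*^{-2}|\nabla\xi|^2$ is tame and bounded below. The operator $t_*^{-2}\Delta$ has tame coefficients in $(\theta,y)$. Hence
$$\psi^\mu=\mu^{-2}t_*^{-2}A_1(t,\mu\xi,\theta,y),\qquad
\Delta\psi^\mu=Q(\mu\xi,\xi,\ell)+\mu^{-1}A_2(t,\mu\xi,\theta,y),$$
with $A_1$ and $A_2$ tame uniformly in $\mu$.

The packet transports $\xi$ and $\ell$ exactly. So the material derivative of $\Delta\psi^\mu$ along the packet is $O(\mu^{-1}t_*^{-2})$. The only other new term in the residual is the Jacobian of $\psi^\mu$ and the total vorticity. It has the same bound, because the Jacobian of two functions of $(\mu\xi,\theta,y)$ is $O(\mu)$. The new path therefore costs $O(h^N)+o(1)$ as $\mu\to\infty$.

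As $t\to\pm\infty$, its vorticity tends, in the variables $(\theta,y)$, to smooth patterns $G_\pm$ with means $U'$ and $U_+'$. Write $U_-=U$. The function $\Phi-tU_\pm$ has a smooth limit. So Theorems 5 and 6 show that the cost of the path bounds the distance from $[G_-]$ to $[G_+(-\theta,y)]$.

For large $\mu$, the pattern $G_-$ is within $O(h^N)$ of the levels in $L^1$. Integrating the residual along trajectories gives $G_+=G_-(\xi_+,\ell_+)+O(h^N)$. The heights $y$ and $\ell_+$ belong to the same zone outside a set of measure $O(h^N)$. Thus $G_+$ is also within $O(h^N)$ of the levels in $L^1$. Now apply (\ref{round}) at both ends. $\square$

\sect{7}{\it Proof of Theorem 4.} We first reduce to regular profiles, using the continuity of $\lam U$. Move the levels slightly apart. Approximate the two densities by smooth ones which coincide near the points $v_i=U(y_i)$ and are strictly admissible outside tiny neighborhoods of these points. Small corrections inside the zones preserve the integrals over the zones and the equality of the moments. Make the tiny neighborhoods into new zones, with levels below and above all the values that occur. Both profiles are now regular, and they agree at all division points.

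From now on we write $\lam\rho$ for $\lam U$.

\medskip
{\it Step 1. If two regular densities have the same moments in each zone, they define the same point of $\X$.}

Let $\rho$ range over a bounded subset of $C^\infty$ whose elements are regular with a uniform margin. Let $b$ range over a bounded subset of $C^\infty$, with supports in a fixed compact interval inside one zone. We claim that for all such families and every $\nu$,
\begin{equation}\label{nu}
d(\lam\rho,\lam{\rho+\eps b'''})=O(\eps^\nu)\qquad(\eps\to+0).
\end{equation}
For $\nu=1/p$ this follows from (\ref{hold}). We show that if it holds for $\nu$, then it holds for $4\nu/3$.

Take a cutoff $\chi$, supported in an interval inside the zone and equal to $1$ on the supports. Use the packet with
$$w=c\chi\cos\theta+\frac{16\,\eps b}{3\pi c^2h^3\rho}\cos2\theta,\qquad A\eps\le h^3\le2A\eps .$$
We fix $c$ small and then $A$ large, so that Theorem 8(b) applies. For this $w$ we have $\frac\pi4h^3\rho\,\overline{w^3}=\eps b$.

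By Theorem 8(a), the difference $\rho+\eps b'''-\rho_+$ is $O(h^4)$, and its moments are $O(h^N)$. It is supported in the same interval as $\chi$. Hence it equals $h^4b_1'''+O(h^N)$, where $b_1$ is supported in that interval and bounded in $C^\infty$. Apply (\ref{nu}) to $\rho_+$ and $b_1$, and use (\ref{hold}) for the remainder. The distance in (\ref{nu}) is then $O(h^{N/p})+O(h^{4\nu})$. For large $N$ this is $O(\eps^{4\nu/3})$, which proves the claim.

Take $\nu=2$ and subdivide the segment from $\rho$ to $\rho+b'''$. We get $\lam\rho=\lam{\rho+b'''}$ whenever both densities are regular. If two regular densities have the same moments in each zone, we can cut off their difference near the ends of the zones and restore its moments. This approximates the difference by sums of functions $b'''$ as above. Step 1 follows by continuity.

\medskip
{\it Step 2. Transfer between zones.}

Consider all regular densities with the given integrals over the zones and the given total moments. They form a convex set. On this set, by Step 1, $\lam\rho$ is a continuous function $\Xi(q)$ of the numbers
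$$q_{ij}=\int_0^{y_i}(U-v_i)^j\,dy=\int_0^{v_i}(v-v_i)^j\rho\,dv,\qquad 0<i<m,\quad j=1,2 .$$
The vector $q$ ranges over a convex open set. We must show that $\Xi$ is constant. Formula (\ref{flux}) is not enough here. A wave which does not vanish at $y_i$ would mix the levels of two zones, while a wave which vanishes there transfers nothing at order $h^3$.

Fix $i$, $j$, and a value of $q$. Choose a representative whose density is constant near $v_i$. Nearby values of $q$ are obtained by adding small multiples of fixed bump functions supported away from $v_i$. By translating $y$, changing the frame and rescaling time, we may assume that $y_i=0$ and that $U=y$ on an interval around $0$.

Let $\chi$ be a cutoff in this interval, equal to $1$ near $0$. Put
$$\eta=h^{16},\qquad a=\chi y,\qquad b=\chi y^j,$$
and take
\begin{equation}\label{inc}
g_-=2\eta\,(a\cos\theta-b\sin2\theta)+O(\eta^2).
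\end{equation}

We choose the higher terms so that the packet preserves the zones. The label $\ell$ satisfies $\ell_t=h(\Psi_\theta\ell_y-\Psi_y\ell_\theta)$. So the coefficient of $h^{n+1}$ in $\ell_+$ is $\pi\pa^{-1}g_{-,n}$, plus terms determined by the earlier coefficients of $g_-$. A choice $g_{-,n}=\chi(y)c_n(\theta)$ makes it independent of $\theta$ at $y=0$.

No correction is needed for $n<32$. Up to that order the equations are linear, and $g=g_-$. On the mode $e^{ik\theta}$ the first equation in (\ref{wkb}) has the formal solution
$$\Psi=-\frac1{k^2}\sum_{l\ge0}\frac1{l!}\,\pa_t^l\Big(\frac1{1+t^2}\Big)\Big(\frac{ih\pa_y}k\Big)^lg_- .$$
Thus $\int\Psi_\theta\,dt=\pi\pa^{-1}g_-$, which vanishes at $y=0$.

With these choices $\ell_+(\theta,0)$ is constant up to $O(h^N)$. Since area is preserved, the constant is $O(h^N)$. So Theorem 8(b) applies. The total vorticity below $y=0$ is also preserved up to $O(h^N)$. Hence $W=U_+-U$ satisfies $W(0)=O(h^N)$.

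We compute $W$ by a normal form transformation. For this computation let $g=\omega-1$, including its mean, and let $u'=u-(y,0)$. Since $\psi$ has compact support, its Fourier coefficients in $x$ are
$$\psi_k=\G_k*g_k,\qquad \G_k(y)=-\frac{e^{-|k||y|}}{2|k|},\quad k\ne0 .$$
Let $\phi(y)$ be a smooth test function, and let square brackets denote its divided differences. Define $\psi^\phi$ by $\psi^\phi_0=0$ and
$$\psi^\phi_k(y)=\int\G_k(y-y')\,\phi[y,y']\,g_k(y')\,dy'.$$

Up to the residual we have $\U_t=\overline{\psi_xg}$ and $g_t=-yg_x-u'\cdot\nabla g$. Symmetrization in $y,y'$ shows that the term $-yg_x$ contributes exactly $\int\phi\,\overline{\psi_xg}\,dy$ to the time derivative of $\frac12\int\overline{g\psi^\phi}\,dy$. The latter integral vanishes at $t=\pm\infty$. Therefore
\begin{equation}\label{normal}
\int\phi W\,dy=-\iint\overline{g\,u'\cdot\nabla\psi^\phi}\,dy\,dt+O(h^N).
\end{equation}

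Let $g^0$ be the leading term of (\ref{inc}), with $\theta=K(x-ty)$. Replacing $g$ by $g^0$ throughout the trilinear expression in (\ref{normal}) makes an error $O(\eta^{7/2})$. Indeed, for $|t|\le\eta^{-1/2}$ we have $g-g^0=O(\eta^2)$, so the integral in $y$ changes by $O(\eta^4)$. For larger $|t|$, integration by parts in $y'$ gives
$$\psi_x,\ \psi_x^\phi=O(\eta t^{-2}),\qquad \psi_y,\ \psi^\phi_y=O(\eta|t|^{-1}).$$
So both integrands are $O(\eta^3t^{-2})$ there.

For $g^0$, the means in $x$ select triples of wave numbers with $k_1+k_2+k_3=0$. By Fourier inversion, the time integral gives the factor $2\pi\delta(k_1z_1+k_2z_2+k_3z_3)$, where $z_1,z_2,z_3$ are the heights at which the three factors $g^0$ are taken. This is legitimate because the kernel is smooth off the planes $z_l=z_n$, which are transversal to the resonant plane.

Let the outer factor $g$ have index 1. Write $\G^l$ and $\dot\G^l$ for $\G_{k_l}$ and its derivative at $z_1-z_l$. The two ways of assigning the other indices give the kernel
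\begin{multline*}
i(k_2\G^2\dot\G^3-k_3\dot\G^2\G^3)\big(\phi[z_1,z_3]-\phi[z_1,z_2]\big)\\
+i\,\G^2\G^3\big(k_2\phi[z_1,z_1,z_3]+k_3\phi[z_1,z_1,z_2]\big).
\end{multline*}
On the resonant plane we have $z_3-z_1=\kappa k_2$ and $z_2-z_1=-\kappa k_3$ for some real $\kappa$. The kernel then reduces to
$$-\frac{ik_1}{4|k_2k_3|}\,E(2|\kappa k_2k_3|)\,\phi[z_1,z_2,z_3],\qquad E(s)=(1+s)e^{-s}.$$

The only triples are $\pm(K,K,-2K)$, with heights $c-s$, $c+s$, $c$. For the upper sign, the sum over the three choices of the outer factor is
$$\frac{ih}4\,\Gamma(Ks)\,\phi[c-s,c,c+s],\qquad \Gamma(s)=2E(2|s|)-E(4|s|)>0 .$$
This sum counts each term twice, since two of the wave numbers are equal. The lower sign gives the complex conjugate. Also,
$$\phi[c-s,c,c+s]=\int\phi''(y)\frac{(|s|-|y-c|)_+}{2s^2}\,dy .$$
Collecting the factors and rescaling $c$ and $s$, we obtain
$$\int\phi W=\eta^3\int\phi''B+O(\eta^{7/2}),$$
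where
$$B(y)=\frac{\pi h^3}4\iint_{|c|<|s|}a(y+hc-hs)\,a(y+hc+hs)\,b(y+hc)\,\Gamma(s)\frac{|s|-|c|}{s^2}\,dc\,ds .$$
The leading term of $B$ is $\frac{3\pi}4h^3a^2b$, in agreement with (\ref{flux}).

The function $B$ is smooth in $(h,y)$, and $W$ is a polynomial in $h$ with smooth coefficients. Comparing Taylor coefficients, we get $W=\eta^3B''+O(h^{56})$ uniformly. So, up to $O(h^{56})$, the increments of $q_{i1}$ and $q_{i2}$ are
$$\int_{y<0}W=\eta^3B'(0),\qquad 2\int_{y<0}yW=-2\eta^3B(0).$$

In computing these numbers we may drop the cutoff $\chi$, since $\Gamma$ decays exponentially. If $j=2$, then $B'(0)=0$ by parity, and
$$B(0)=\frac{\pi h^7}4\iint_{|c|<|s|}(c^2-s^2)\,c^2\,\Gamma(s)\frac{|s|-|c|}{s^2}\,dc\,ds<0 .$$
If $j=1$, then $B(0)=0$ by parity, and an integration by parts in $c$ gives
$$B'(0)=\frac{\pi h^5}4\iint_{|c|<|s|}(c^2-s^2)\,|c|\,\frac{\Gamma(s)}{s^2}\,dc\,ds<0 .$$

A correction of size $O(h^N)$ restores the value of $U_+$ at $y_i$ and the total moments. The coordinates of $q$ at the other division points change by $O(h^N)$, by Theorem 8(a).

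Take $N>56p$, and let $e$ be the unit vector of the coordinate $q_{ij}$. We have proved, locally uniformly in $q$, that there is a point $q'$ with
$$q'=q+\eps_he+o(\eps_h),\qquad d(\Xi(q),\Xi(q'))=o(\eps_h).$$
Here $\eps_h$ is a fixed nonzero multiple of $h^{53}$ if $j=1$, and of $h^{55}$ if $j=2$.

Repeat this step $O(1/|\eps_h|)$ times, returning to the chosen representatives by Step 1 each time, and let $h\to0$. Since $\Xi$ is continuous, it is locally constant in the direction $e$. This holds for all $i$ and $j$, so $\Xi$ is constant. $\square$

\sect{8}Neither restriction in Theorem 2 can be dropped.

Let $p=\infty$. A force of cost $\eps$ changes the vorticity of each particle by $O(\eps)$. By conservation of area, the image of a horizontal circle meets that circle. So $\|U'-V'\|_\infty=O(\eps)$, and distinct parallel flows cannot be joined at arbitrarily small cost.

Next, let $p\ge2$ and $H>\sqrt3\,\pi$. The nonmonotone profiles $\pm\sin(2\pi y/H)$ share all the classical integrals. Consider the conserved form $\|\omega\|_2^2-(2\pi/H)^2\|u\|_2^2$ on fields with zero momentum and zero wall circulations. It vanishes on the line through these two profiles and is coercive transversally to it. Under a small force the solution stays near this line, with almost constant energy. So it cannot pass from one profile to the other.

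Theorem 2 also has a consequence for the unforced equations. Let a functional be Lipschitz in $W^{1,p}$ and nonincreasing along smooth unforced solutions. Along a forced solution it grows at a rate at most $C\|f\|_{W^{1,p}}$. It therefore takes equal values at any two monotone flows with the same classical integrals. In this sense there is no further integral, and no entropy, which separates such flows. The statistical theory [R-S] assumes a property of this kind for all flows.

We have not proved that the force can be replaced by a small change of the initial velocity. Nor do we know whether the classical integrals are the only local obstruction near a flow which is not parallel. Our construction needs a steady shear, which acts on the layers for an unlimited time.

\bigskip\bigskip
\centerline{LIST OF REFERENCES}
\medskip

[A-S] A. Agrachev, A. Sarychev, {\it Controllability of 2D Euler and Navier--Stokes equations by degenerate forcing}, Comm. Math. Phys. {\bf 265} (2006), 673--697.

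[A1] V. Arnold, {\it Conditions for nonlinear stability of stationary plane curvilinear flows of an ideal fluid}, Soviet Math. Dokl. {\bf 6} (1965), 773--777.

[A2] V. Arnold, {\it On an a priori estimate in the theory of hydrodynamical stability}, Amer. Math. Soc. Transl. (2) {\bf 79} (1969), 267--269.

[B-M] J. Bedrossian, N. Masmoudi, {\it Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations}, Publ. Math. IH\'ES {\bf 122} (2015), 195--300.

[Bu] G. Burton, {\it Global nonlinear stability for steady ideal fluid flow in bounded planar domains}, Arch. Ration. Mech. Anal. {\bf 176} (2005), 149--163.

[C] J.-M. Coron, {\it On the controllability of 2-D incompressible perfect fluids}, J. Math. Pures Appl. {\bf 75} (1996), 155--188.

[E] G. Edgar, {\it Analytic martingale convergence}, J. Funct. Anal. {\bf 69} (1986), 268--280.

[I-J] A. Ionescu, H. Jia, {\it Nonlinear inviscid damping near monotonic shear flows}, Acta Math. {\bf 230} (2023), 321--399.

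[L] Z. Lin, {\it Nonlinear instability of ideal plane flows}, Int. Math. Res. Not. (2004), no. 41, 2147--2178.

[L-Z] Z. Lin, C. Zeng, {\it Inviscid dynamical structures near Couette flow}, Arch. Ration. Mech. Anal. {\bf 200} (2011), 1075--1097.

[M-Z] N. Masmoudi, W. Zhao, {\it Nonlinear inviscid damping for a class of monotone shear flows in a finite channel}, Ann. of Math. {\bf 199} (2024), 1093--1175.

[O] W. Orr, {\it The stability or instability of the steady motions of a perfect liquid and of a viscous liquid}, Proc. Roy. Irish Acad. A {\bf 27} (1907), 9--138.

[R-S] R. Robert, J. Sommeria, {\it Statistical equilibrium states for two-dimensional flows}, J. Fluid Mech. {\bf 229} (1991), 291--310.

[S1] A. Shnirelman, {\it On the $L^2$-instability and $L^2$-controllability of steady flows of an ideal incompressible fluid}, Journ\'ees \'Equations aux d\'eriv\'ees partielles (1999), 1--8; arXiv:math/0003233.

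[S2] A. Shnirelman, {\it On the control of fluid flows by small forces}, seminar abstract, Courant Institute.

[V-M-W] J. Vanneste, P. Morrison, T. Warn, {\it Strong echo effect and nonlinear transient growth in shear flows}, Phys. Fluids {\bf 10} (1998), 1398--1404.

[W] G. Wang, {\it Nonlinear stability of plane ideal flows in a periodic channel}, arXiv:2503.23857.

[Z] V. Zakharov, {\it Benney equations and quasiclassical approximation in the method of the inverse problem}, Funct. Anal. Appl. {\bf 14} (1980), 89--98.

\end{document}
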